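# The sharp entropy threshold for absolute continuity of Furstenberg measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a finitely supported, Zariski dense random walk on a non-compact simple Lie group, with algebraic entries or, more generally, with exponential separation. We prove that its stationary measure on the flag variety is absolutely continuous whenever the entropy of the walk exceeds its rate of volume contraction. For $\mathrm{PSL}_2(\mathbb R)$ the condition is $h>2\chi$. The threshold is sharp. The main step is a conditional mixing theorem for random matrix products.

## 1. Introduction

Let $G$ be a connected non-compact simple real Lie group with trivial centre, viewed inside $\mathrm{GL}(\mathfrak g)$ through the adjoint representation. Let $G=KAN$ be an Iwasawa decomposition and $P\supset AN$ the minimal parabolic subgroup. Let $m$ be the $K$-invariant probability measure on the flag variety $X=G/P$, and put $J_g=d(g_*m)/dm$.

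Throughout, $\mu$ is a finitely supported probability measure on $G$ whose support generates a Zariski dense subgroup, and $\mu^n$ is its $n$-th convolution power. The *Furstenberg measure* $\nu$ is the unique probability measure on $X$ with $\mu*\nu=\nu$. With $H$ denoting Shannon entropy, set
$$h=\lim_{n\to\infty}\frac{H(\mu^n)}n,\qquad \Lambda=\iint\log J_g(gx)\,d\nu(x)\,d\mu(g).$$
For $\mathrm{PSL}_2(\mathbb R)$ we have $\Lambda=2\chi$, where $\chi$ is the Lyapunov exponent. For $\mathrm{PSL}_k(\mathbb R)$ we have $\Lambda=\sum_{i<j}(\chi_i-\chi_j)$.

We call $\mu$ *exponentially separated* if, for some $C$ and all $n\ge1$, distinct elements of $\operatorname{supp}\mu^n$ are at least $e^{-Cn}$ apart in norm. By Liouville's inequality, this holds if the elements of $\operatorname{supp}\mu$ have algebraic entries in some basis. We call $\mu$ *free* if distinct words of equal length in $\operatorname{supp}\mu$ have distinct products.

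### Previous results

The problem is to decide when $\nu\ll m$.

* Bárány, Pollicott and Simon [BPS] found the first finitely supported examples, for almost every parameter in certain families.
* Bourgain [Bo], Benoist–Quint [BQ2], Lequen [Le] and Kogler [Ko] obtained examples, even with $C^r$ densities, from walks near a compact subgroup with strong spectral gap properties.
* For exponentially separated $\mu$ on $\mathrm{PSL}_2(\mathbb R)$, Hochman and Solomyak [HS] proved $\dim\nu=\min(1,h/2\chi)$. They left absolute continuity open [HS, Remark 1.2(4)]. See [RR] for dimension on $\mathbb{CP}^1$.
* The strongest general criterion I know is due to Kittle [Ki]. On $\mathrm{PSL}_2(\mathbb R)$ it gives $\nu\ll m$ when
$$\frac h\chi>C\Big(\max\Big\{1,\log\frac{\log M_\mu}{h}\Big\}\Big)^2 .$$
Here $M_\mu<\infty$ is the rate of exponential separation, and $C$ depends on norm and non-degeneracy bounds for $\mu$.
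* Bénard [Be] recently proved singularity for discrete subgroups of $\mathrm{PSL}_2(\mathbb R)$. The cocompact case was obtained independently by Kosenko and Tiozzo [KT].

The recent absolute continuity theorems of [ARW] and [JS] concern convolutions and projections of fractal measures. The second paper names stationary measures as a further direction.

### New results

**Theorem A.** *If $\mu$ is exponentially separated and $h>\Lambda$, then $\nu$ is absolutely continuous. If $\mu$ is also free, the density lies in $L^p(m)$ for some $p>1$.*

Thus the right side of Kittle's condition can be replaced by the optimal constant $2$, and the result holds in every rank. Sharpness is expressed by the next statement, which follows from classical results and needs no separation.

**Proposition B.** *If $h<\Lambda$, then $\nu$ is singular. The same holds if $h=\Lambda$ and the semigroup generated by $\operatorname{supp}\mu$ is a dense subgroup of $G$.*

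**Corollary C.** *Suppose that $\operatorname{supp}\mu$ has algebraic entries and that the semigroup it generates is a group $\Gamma$. Assume that $\Gamma$ is dense in $G$, or that $G=\mathrm{PSL}_2(\mathbb R)$. Then $\nu\ll m$ if and only if $h>\Lambda$.*

**Corollary D.** *For every $p_0>0$ there is a neighbourhood $U$ of $K$ such that $\nu\ll m$ for every exponentially separated $\mu$ supported in $U$ whose atoms have mass at least $p_0$.*

The neighbourhood does not depend on heights or degrees of the entries. This upgrades [HS, Theorem 1.3] from full dimension to absolute continuity. I do not know whether separation can be removed from Theorem A.

### The idea

Wormell [W] showed, for certain baker's maps, that mixing survives conditioning on a partial observation. The conditional measure is fractal, but it has power decay at high frequencies, and an arbitrarily small power suffices. We prove a loosely analogous statement for random matrix products, and adopt Wormell's term *conditional mixing* for it.

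After $n$ steps the walk has about $e^{hn}$ typical positions in a region of volume about $e^{\Lambda n}$. If $h>\Lambda$, observing the position up to a small error is only a partial observation. In Section 3 we choose such an observation so that the conditional laws damp high frequencies by a power. We then use this gain twice. Section 4 shows that the density of $\mu^n*m$ is essentially subexponential, and Section 5 deduces absolute continuity.

Several ideas are borrowed. Combining full dimension with a small power gain is due to Shmerkin [Sh]. Decompositions of the walk into blocks with small random perturbations appear in [HS, Ki]. The use of flattening follows Bourgain–Gamburd [BG], and the use of double transitivity in Lemma 3.6 follows Bourgain–Yehudayoff [BY].

## 2. Conventions and quoted results

Let $d=\dim G$. Give $\mathfrak g$ the inner product defined by the Cartan involution. Then $\|g^{-1}\|=\|g\|$, and the sets $B(r)=\{g\in G:\|g-1\|\le r\}$ are symmetric. Put $B=B(1/10)$.

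Give $X$ a $K$-invariant Riemannian metric, and write $\|f\|_{\rm Lip}=\|f\|_\infty+\operatorname{Lip}(f)$. The image of a measure $\sigma$ under inversion is $\check\sigma$. Functions are real-valued. The unitary representation $\pi$ on $L^2(m)$ is
$$\pi(g)f=J_g^{1/2}\,f\circ g^{-1},\qquad \pi(\sigma)=\int\pi(g)\,d\sigma(g).$$
The positive constants $c,C$ may change from line to line.

Define the Iwasawa cocycle by $gk\in K\exp(I(g,kP))N$ for $k\in K$. If $2\varrho$ is the sum of the positive roots with multiplicity, then $\log J_g(gx)=2\varrho(I(g,x))$.

We use the following results. For (F1)–(F3) see [BQ1, Chapters 10 and 13], and for (F3) also [EM, Section 4].

**(F1) Large deviations.** There is a vector $\lambda$ in the open Weyl chamber, with $2\varrho(\lambda)=\Lambda$, such that for every $\varepsilon>0$ and some $c>0$,
$$\sup_x\mu^n\{g:|I(g,x)-n\lambda|>\varepsilon n\}\lesssim e^{-cn}.$$
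The same holds with the Cartan projection of $g$ in place of $I(g,x)$.

**(F2) Contraction.** There is $c_*>0$ such that $|(\mu^n*m)(\varphi)-\nu(\varphi)|\lesssim e^{-c_*n}\|\varphi\|_{\rm Lip}$.

**(F3) Expansion.** In a finite-dimensional representation of $G$ without nonzero invariant vectors, $\mu^n\{g:|gv|\le e^{cn}|v|\}\lesssim e^{-cn}$ for some $c>0$, uniformly in $v\neq0$. This applies to $\check\mu$ as well.

**(F4) Shannon's theorem** [De, KV]. If $g$ has law $\mu^n$, then $-\frac1n\log\mu^n(g)\to h$ in probability. If $\mu$ is free, this quantity is an average of bounded i.i.d. variables, so deviations have exponentially small probability.

**(F5) Flattening** ([BISG, Lemma 4.1], extending [BdS]). Let $P_\delta$ be the $L^1$-normalised indicator of the $\delta$-ball about $1$ in $G$, and let $H^{(\rho)}$ be the $\rho$-neighbourhood of $H$, both in the Hilbert–Schmidt norm. Given $\alpha,\kappa>0$, there is $\gamma>0$ such that the following holds for small $\delta$. Let $\omega$ be a symmetric probability measure supported in $B$, with $\|\omega*P_\delta\|_2\ge\delta^{-\alpha}$. Suppose that
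$$(\omega*\omega)(H^{(\rho)})\le\delta^{-\gamma}\rho^\kappa$$
for all $\rho\ge\delta$ and all proper closed connected subgroups $H$. Then $\|\omega*\omega*P_\delta\|_2\le\delta^\gamma\|\omega*P_\delta\|_2$.

**In Sections 3–5 we assume the hypotheses of Theorem A.** Fix $L\ge1$ so that distinct elements of $\operatorname{supp}\mu^n$ are at least $e^{-Ln}$ apart and
$$\|g\|^2,\quad \operatorname{Lip}(g:X\to X),\quad \|J_g\|_{\rm Lip}\ \le\ e^{Ln}\qquad(g\in\operatorname{supp}\mu^n).$$
We write $\varepsilon_n$ for a sequence that tends to $0$, and does so exponentially if $\mu$ is free.

## 3. Conditional mixing

For subspaces $V\ne0$ and $W$ of $\mathfrak g$, let
$$\operatorname{gap}(V,W)=\max_{v\in V,\ |v|=1}\operatorname{dist}(v,W).$$
On subspaces of a fixed dimension this is a metric, for which $g$ is $\|g\|^2$-Lipschitz.

**Lemma 3.1.** *There are $C,c>0$ such that, uniformly over nonzero $V$ and proper $W$,*
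$$\mu^n\{g:\operatorname{gap}(gV,W)\le e^{-Cn}\}\lesssim e^{-cn}.$$
*The same holds for $\check\mu$.*

*Proof.* First suppose $\dim V=\dim W=i$. Represent the two spaces by unit vectors $v,w\in\bigwedge^i\mathfrak g$. Since $\mathfrak g$ is simple, no unit decomposable vector is $G$-invariant. By compactness, the components of $v,w$ in the invariant complement of the fixed vectors have norms bounded below.

By (F3), outside probability $O(e^{-cn})$ we have $|gv|\ge2$ and $|g^{-1}w|\ge2$. If also $\operatorname{gap}(gV,W)\le e^{-Cn}$, then $w=\pm gv/|gv|+O(e^{-Cn})$. Hence $|g^{-1}w|\le\frac12+O(e^{(dL-C)n})$, a contradiction for $C>dL$ and large $n$.

For the general case use downward induction on $\dim V$. The case $V=\mathfrak g$ is trivial. Write $g=g_1g_2$ with independent factors of lengths $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$, and let $g_2'$ be an independent copy of $g_2$. By Cauchy–Schwarz,
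$$\mathbb P(\operatorname{gap}(gV,W)\le\rho)^2\le\mathbb P\big(\operatorname{gap}(g_1g_2V,W)\le\rho,\ \operatorname{gap}(g_1g_2'V,W)\le\rho\big).$$
By the first case, outside probability $O(e^{-cn})$ there is a unit vector $v\in g_2'V$ at distance more than $e^{-C'n}$ from $g_2V$. Put $V'=g_2V+\mathbb Rv$, which is independent of $g_1$. On the event on the right,
$$\operatorname{gap}(g_1V',W)\le3e^{C'n}\|g_1\|^2\rho .$$
Take $\rho=e^{-Cn}$ with $C$ large and apply the induction hypothesis to $g_1$. ∎

**Lemma 3.2.** *There are $r_0,C>0$ with the following property. Let $\beta_1,\dots,\beta_d$ be independent random elements of $B(r_0)$, with independent copies $\beta_j'$. Put $s_j=\beta_{j+1}\cdots\beta_d$ and $Y_j=\log(s_j^{-1}\beta_j^{-1}\beta_j's_j)\in\mathfrak g$. If $0<\dim V=\dim W<d$ and $\rho>0$, then*
$$\mathbb P\big(\operatorname{gap}(\beta_1\cdots\beta_dV,W)\le\rho\big)^{2^d}\le\mathbb P\big(|\det(Y_1,\dots,Y_d)|\le C\rho\big).$$

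*Proof.* Apply Cauchy–Schwarz once in each variable. The left side is then at most the probability that all $2^d$ products, formed by choosing $\beta_j$ or $\beta_j'$ in each place, send $V$ within $\rho$ of $W$.

On this event, compare the unprimed product with the one primed only in place $j$. This gives $\operatorname{gap}(\exp(Y_j)V,V)\le4\rho$. Let $\Pi$ be the orthogonal projection onto $V$, and put $E=\exp(Y_j)-1$. Then $\|(1-\Pi)E\Pi\|\lesssim\rho$, and $\|E\|\le\frac12$ if $r_0$ is small. By induction on $k$,
$$\|(1-\Pi)E^k\Pi\|\le k2^{1-k}\|(1-\Pi)E\Pi\|.$$
The power series for $\operatorname{ad}Y_j=\log(1+E)$ therefore gives $\|(1-\Pi)(\operatorname{ad}Y_j)\Pi\|\lesssim\rho$.

The space $V$ is not an ideal. By compactness of the Grassmannian, some unit vector $Y$ satisfies $\|(1-\Pi)(\operatorname{ad}Y)\Pi\|\gtrsim1$, uniformly in $V$. If the determinant is nonzero, Cramer's rule expresses $Y$ in terms of the $Y_j$ with coefficients $O(1/|\det(Y_1,\dots,Y_d)|)$. Hence the determinant is $O(\rho)$. ∎

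The next lemma is the only place where $h>\Lambda$ is used.

**Lemma 3.3.** *There is $b\in(0,1)$ such that, for large $n$, $\operatorname{supp}\mu^n$ contains disjoint sets, called cells, of total mass $1-\varepsilon_n$ with the following property. Each cell $Q$ has a centre $\bar u\in\operatorname{supp}\mu^n$ with $Q\subset\bar uB(e^{-bn})$, and $\mu^n(u)\le e^{-bn}\mu^n(Q)$ for all $u\in Q$.*

*Proof.* Choose $b$ with $(d+4)b\le h-\Lambda$. Discard the atoms of mass greater than $e^{-(h-b)n}$. Also discard those whose Cartan projection is more than $\varepsilon n$ from $n\lambda$. By (F1) and (F4), this costs mass $\varepsilon_n$.

The Haar density in Cartan coordinates is $O(e^{2\varrho})$. So for small $\varepsilon$ the unit neighbourhood of the remaining set, in a left-invariant metric, has volume $O(e^{(\Lambda+b)n})$. A maximal separated subset then gives a partition of the remaining set into $O(e^{(\Lambda+(d+1)b)n})$ pieces, each inside a set $\bar uB(e^{-bn})$.

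Discard the pieces of mass less than $e^{-(\Lambda+(d+2)b)n}$, at a total cost $O(e^{-bn})$. In the others, each atom has relative mass at most $e^{-(h-\Lambda-(d+3)b)n}\le e^{-bn}$. ∎

The law on a single cell might concentrate near a coset of a subgroup, or be spread out at only a few scales. We deal with both problems by observing many blocks of geometrically decreasing lengths.

**Proposition 3.4.** *For every $M\ge1$ there is $\kappa>0$ such that, for every $\varepsilon>0$, there is $c>0$ for which the following holds for large $n$. There is a finite decomposition*
$$\mu^n=\sum_ip_i\,\bar g_i\sigma_i+\mu_n^{\rm bad}.\tag{1}$$
*Here $p_i>0$, $\bar g_i\in\operatorname{supp}\mu^n$, and $\mu_n^{\rm bad}\ge0$ has mass $\varepsilon_n$. Each $\sigma_i$ is a probability measure on $B(e^{-cn})$, with left translate $\bar g_i\sigma_i$. Moreover*
$$\sigma_i\{\beta:\operatorname{gap}(\beta V,W)\le\rho\}\le e^{\varepsilon n}\rho^\kappa\tag{2}$$
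*whenever $\rho\ge e^{-Mn}$ and $0<\dim V=\dim W<d$.*

*Proof.* **The observation.** Let $\theta=b/(10L)$ and $n_j=\lfloor\theta^jn\rfloor$. Fix $k\ge d$, to be chosen last, and take $n$ large in terms of $k$. Split the walk into independent blocks
$$g=w_0\,u_1w_1\,u_2w_2\cdots u_kw_k .$$
For $j\ge1$, the block $u_j$ has length $n_j$ and $w_j$ has length $n_{j+1}$. The block $w_0$ takes up the remaining length.

Condition on each $u_j$ lying in a cell, at a cost $\varepsilon_n$. The blocks remain independent. The *observation* consists of all the $w_j$ and the cells of all the $u_j$. Let $\bar u_j$ be the centres of these cells, and put
$$y_j=w_j\bar u_{j+1}w_{j+1}\cdots\bar u_kw_k,\qquad\beta_j=y_j^{-1}\bar u_j^{-1}u_jy_j .$$
Then $g=y_0\beta_1\cdots\beta_k$. Given the observation, the $\beta_j$ are independent.

For $j\geq1$ the word $y_j$ has length at most $3\theta n_j$. Thus $\|y_j\|^2\le e^{0.3bn_j}$ and $\beta_j\in B(e^{-bn_j/2})$. We take $\bar g=y_0$, and let $\sigma$ be the conditional law of $\beta_1\cdots\beta_k$. It has the required support.

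**One scale.** Fix $1\le r\le k-d+1$. Given the observation, let $u_j'$ be independent copies of the $u_j$, and define $\beta_j'$ from them. For the factors $\beta_r,\dots,\beta_{r+d-1}$, the vectors of Lemma 3.2 are
$$Y_j=v_j^{-1}w_j^{-1}T_j,\qquad T_j=\log(u_j^{-1}u_j'),\qquad v_j=(w_j^{-1}y_j)\,\beta_{j+1}\cdots\beta_{r+d-1}.$$
Let $W_j$ be the span of $Y_{j+1},\dots,Y_{r+d-1}$, a proper subspace.

For the moment, average over the observation too. Both $v_j$ and $W_j$ depend only on blocks of index greater than $j$. So $w_j$ is independent of $(T_j,v_j,W_j)$.

By Lemma 3.3, $u_j\ne u_j'$ outside probability $e^{-bn_j}$. In that case separation gives $|T_j|\ge e^{-2Ln_j}$. Apply Lemma 3.1 to $w_j^{-1}$, the line $\mathbb RT_j$ and the space $v_jW_j$. Since $\|v_j\|,\|w_j\|\le e^{Ln_j}$, we obtain
$$\operatorname{dist}(Y_j,W_j)\ge e^{-Cn_j}$$
outside probability $O(e^{-cn_{j+1}})$. The absolute value of the determinant is the product of these distances. Hence
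$$\mathbb P\big(|\det(Y_r,\dots,Y_{r+d-1})|<e^{-C_1\theta^rn}\big)\le e^{-2c_1\theta^rn},$$
where $C_1,c_1>0$ **do not depend on $r$ or $k$**.

Move into $\mu_n^{\rm bad}$ every observation for which, for some $r$, the conditional probability of this event exceeds $e^{-c_1\theta^rn}$. By Markov's inequality the cost is exponentially small.

For a remaining observation, put $\rho_r=e^{-2C_1\theta^rn}$. Fix the $\beta_j$ outside the window $r\le j<r+d$. Then $\operatorname{gap}(\beta_1\cdots\beta_kV,W)\le\rho_r$ implies $\operatorname{gap}(\beta_r\cdots\beta_{r+d-1}V',W')\le2\rho_r$ for fixed spaces $V',W'$. Lemma 3.2 gives
$$\sigma\{\beta:\operatorname{gap}(\beta V,W)\le\rho_r\}\le\rho_r^{\kappa_0},\qquad\kappa_0=2^{-d-1}c_1/C_1.\tag{3}$$

**All scales.** Let $\kappa=\theta\kappa_0\min(1,2C_1/M)$, which is independent of $k$. We have $\rho_r=\rho_{r-1}^\theta$ and $\rho_1=(e^{-Mn})^{2C_1\theta/M}$. By monotonicity, (3) gives the bound $\rho^\kappa$ for all $e^{-Mn}\le\rho\le\rho_{k-d+1}$.

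Finally choose $k$ with $2C_1\kappa\theta^{k-d+1}\le\varepsilon$. For $\rho\ge\rho_{k-d+1}$, the right side of (2) is then at least $1$. ∎

**Proposition 3.5 (conditional mixing).** *Given $M\ge1$ and $\alpha>0$, there are an integer $l\ge1$ and $c>0$ such that, for large $n$, there is a decomposition (1), with $\operatorname{supp}\sigma_i\subset B(e^{-cn})$, having the following property. For each $\tau\in\{\sigma_i,\check\sigma_i\}$ there is $F\in L^2(G)$, supported in $B$ and with $\|F\|_2\le e^{\alpha n}$, such that all Lipschitz $f$ on $X$ satisfy*
$$\|\pi(\tau)f\|_2^{2l}\le\|f\|_2^{2l-1}\big(\|\pi(F)f\|_2+Ce^{-Mn}\|f\|_{\rm Lip}\big).\tag{4}$$

*Proof.* Take $\kappa$ from Proposition 3.4, and then $\gamma$ from (F5) with parameters $\alpha/M$ and $\kappa$. Apply Proposition 3.4 with $\varepsilon=M\gamma/2$. Put $\delta=e^{-Mn}$ and $\omega=\check\tau*\tau$.

For large $n$, any fixed power of $\omega$ is supported in $B$. It also satisfies (2) up to a constant: condition on all its factors except one with law $\sigma_i$.

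Let $H$ be a nontrivial proper closed connected subgroup, with Lie algebra $\mathfrak h$. Every $g\in B\cap H^{(\rho)}$ has $\operatorname{gap}(g\mathfrak h,\mathfrak h)\le2\rho$. The trivial subgroup is contained in such an $H$. So fixed powers of $\omega$ satisfy the non-concentration hypothesis of (F5).

Initially $\|\omega*P_\delta\|_2\lesssim\delta^{-d/2}$, and convolution with a probability measure does not increase this norm. After at most $\lceil d/\gamma\rceil$ applications of (F5), we get $\|F\|_2\le e^{\alpha n}$ for
$$F=\omega^l*P_\delta,\qquad l=2^{\lceil d/\gamma\rceil}.$$

The operator $S=\pi(\omega)=\pi(\tau)^*\pi(\tau)$ is a positive contraction. Jensen's inequality for its spectral measure gives
$$\langle Sf,f\rangle^l\le\|f\|_2^{2l-2}\langle S^lf,f\rangle\le\|f\|_2^{2l-1}\|S^lf\|_2 .$$
Since $\pi(F)=S^l\pi(P_\delta)$ and $\|\pi(P_\delta)f-f\|_2\lesssim\delta\|f\|_{\rm Lip}$, inequality (4) follows. ∎

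To use (4) we need two bounds on $\pi(F)$. For $Z\in\mathfrak g$, write $Z\varphi(x)=\frac{d}{ds}\big|_{s=0}\varphi(\exp(sZ)x)$. Fix an orthonormal basis $Z_1,\dots,Z_d$. For smooth $\Psi:X\to\mathfrak g$ with coordinates $\Psi_j$, put $D\Psi=\sum_jZ_j\Psi_j$. The chain rule gives
$$(D\Psi)\circ g=D\big(g^{-1}(\Psi\circ g)\big).\tag{5}$$
Functions $D\Psi$ with $\Psi$ small will serve as high-frequency functions.

**Lemma 3.6.** *There is $c_0>0$ such that, for $F\in L^2(G)$ supported in $B$:*

1. *$\|\pi(F)f\|_2\lesssim\|F\|_2\|f\|_1$.*
2. *If $\psi=D\Psi$ with $\|\psi\|_\infty\le1$ and $\|\Psi\|_\infty\le r\le1$, then $\|\pi(F)\psi\|_2\lesssim r^{c_0}\|F\|_2$.*

*Proof.* For every $x$,
$$\int_B\varphi(gx)^2dg\le\int_{KB}\varphi(gx)^2dg=\operatorname{vol}(KB)\|\varphi\|_2^2 .$$
So $\|\pi(F)^*\varphi\|_\infty\lesssim\|F\|_2\|\varphi\|_2$, and the first claim follows by duality.

For the second, fix a smooth compactly supported $\phi\ge1_B$ on $G$. If $\|\varphi\|_2=1$, two applications of Cauchy–Schwarz give
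$$\langle\pi(F)\psi,\varphi\rangle^2\le\|F\|_2^2\int\phi(g)\langle\pi(g^{-1})\psi,\varphi\rangle^2dg\le\|F\|_2^2\,\|\Theta\|_{L^2(m\times m)},$$
where
$$\Theta(x,x')=\int\phi(g)\big(J_{g^{-1}}(x)J_{g^{-1}}(x')\big)^{1/2}\psi(gx)\psi(gx')\,dg .$$
Clearly $|\Theta|\lesssim1$. We improve this by integrating by parts in directions that move $x$ and fix $x'$.

Let $E_x:\mathfrak g\to T_xX$ be the derivative of the orbit map. Let $\mathfrak p_x$ be its kernel, and $\Pi_x$ the orthogonal projection onto $\mathfrak p_x$. The function
$$\eta(x,x')=\det(E_x\Pi_{x'}E_x^*)\ge0$$
is real analytic on the compact connected manifold $X\times X$. It is positive at opposite flags, where $\mathfrak p_x+\mathfrak p_{x'}=\mathfrak g$. The standard sublevel estimate for analytic functions gives $(m\times m)\{\eta<s\}\lesssim s^c$.

Where $\eta>0$, put $R=\Pi_{x'}E_x^*(E_x\Pi_{x'}E_x^*)^{-1}E_x$. This maps $\mathfrak g$ into $\mathfrak p_{x'}$, satisfies $E_xR=E_x$, and has norm $O(1/\eta)$. Let $\partial_Z$ denote differentiation on $G$ along $s\mapsto g\exp(sZ)$. By (5),
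$$\psi(gx)=\sum_{i,j}\langle g^{-1}Z_j,Z_i\rangle\,\partial_{RZ_i}\big[\Psi_j(gx)\big],\qquad\text{while}\qquad\partial_{RZ_i}\big[\psi(gx')\big]=0 .$$
Since $G$ is unimodular, integration by parts gives $|\Theta|\lesssim r/\eta$. Splitting at $\eta=r^{1/2}$ yields $\|\Theta\|_2^2\lesssim r^{c/2}+r$. ∎

## 4. The densities are essentially subexponential

Let $f_n=\sum_g\mu^n(g)J_g$ be the density of $\mu^n*m$. Define
$$\zeta=\inf\Big\{a>0:\int_{\{f_n>e^{an}\}}f_n\,dm\to0\Big\}\in[0,L].$$
We will prove that $\zeta=0$.

Let $o$ be the base point of the symmetric space $G/K$. For $z=kP$ with $k\in K$, the point $q_n(z)=k\exp(n\lambda)o$ is well defined. We have
$$J_{k\exp(n\lambda)}(z)=e^{\Lambda n},\qquad J_{gg'}=J_g\cdot (J_{g'}\circ g^{-1}),\qquad |\log J_{g'}|\lesssim\operatorname{dist}(o,g'o).$$
Consequently
$$|\log J_g(z)-\Lambda n|\le C_2\operatorname{dist}(go,q_n(z)).\tag{6}$$

The following is a uniform form of the familiar sublinear tracking property.

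**Lemma 4.1.** *For every $\varepsilon>0$, $\ \sup_x\mu^n\{g:\operatorname{dist}(go,q_n(gx))>\varepsilon n\}\to0$.*

*Proof.* Write $g=g_n\cdots g_1$ and $x=k_0P$ with $k_0\in K$. Take successive Iwasawa decompositions $g_jk_{j-1}=k_ja_ju_j$. The elements $a_j\in A$ and $u_j\in N$ stay in fixed compact sets. Put $b_j=a_j\cdots a_1=\exp I(g_j\cdots g_1,x)$ and $b_0=1$. Then $gx=k_nP$ and
$$gk_0=k_nb_n\,(b_{n-1}^{-1}u_nb_{n-1})\cdots(b_0^{-1}u_1b_0).$$

By (F1), with probability tending to $1$ uniformly in $x$, we have $|\log b_j-j\lambda|\le\varepsilon'j$ for all $n^{1/3}\le j\le n$. Take $\varepsilon'$ small. Since $\lambda$ is in the open chamber, $b_j^{-1}u_{j+1}b_j$ then moves $o$ by $O(e^{-cj})$ for $j\ge n^{1/3}$. Each earlier factor moves $o$ by $O(n^{1/3})$. Hence $\operatorname{dist}(go,q_n(gx))\lesssim\varepsilon'n+n^{2/3}$. ∎

The definition of $\zeta$ uses a starting point with law $m$. The next lemma makes it uniform in the starting point.

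**Lemma 4.2.** *For every $a>\zeta$ there are Borel sets $S_n(g)\subset X$, for $g\in G$, such that*
$$\sum_g\mu^n(g)\,J_g\,1_{S_n(g)}\le e^{an}\tag{7}$$
*and*
$$\inf_x\mu^n\{g:gx\in S_n(g\beta)\text{ for all }\beta\in B\}\to1.\tag{8}$$

*Proof.* Choose $a'>\zeta$ and $\varepsilon>0$ with $a'+6C_2\varepsilon\le a$. Put
$$\Omega(z,s)=\mu^n\{g:\operatorname{dist}(go,q_n(z))\le sn\}.$$
Let $S_n(g)$ consist of those $z$ for which
$$\operatorname{dist}(go,q_n(z))\le2\varepsilon n\quad\text{and}\quad\Omega(z,2\varepsilon)\le e^{(a'-\Lambda+4C_2\varepsilon)n}.$$
Then (7) follows from (6).

For (8), fix $x$, and take independent $g\sim\mu^n$ and $x'\sim m$. With probability tending to $1$ uniformly in $x$, we have $f_n(gx')\le e^{a'n}$, and both $q_n(gx)$ and $q_n(gx')$ lie within $\varepsilon n$ of $go$. On this event (6) gives
$$\Omega(gx,2\varepsilon)\le\Omega(gx',4\varepsilon)\le e^{(-\Lambda+4C_2\varepsilon)n}f_n(gx')\le e^{(a'-\Lambda+4C_2\varepsilon)n}.$$
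Since $\operatorname{dist}(g\beta o,go)=O(1)$ for $\beta\in B$, this proves (8). ∎

**Proposition 4.3.** $\zeta=0$.

*Proof.* Suppose $\zeta>0$. Apply Proposition 3.5 with $M=L$ and $\alpha=\zeta/4$, and put $s=\zeta/(8l)$. Now take any $a>\zeta$. Note that $s$ does not depend on $a$.

The function $f=\min(f_n,e^{an})$ satisfies
$$1-o(1)\le\|f\|_1\le1,\qquad\|f\|_2^2\le e^{an},\qquad\|f\|_{\rm Lip}\le e^{Ln}.$$
Let $\phi_i$ be the density of $\sigma_i*(fm)$. For large $n$ we have $\phi_i\le2\pi(\sigma_i)f$. By (4) and Lemma 3.6(1),
$$\|\phi_i\|_2^2\lesssim\exp\Big(\Big(a-\frac a{2l}+\frac\zeta{4l}\Big)n\Big)\le e^{(a-2s)n}.$$
With $T=e^{(a-s)n}$, it follows that $\int_{\{\phi_i>T\}}\phi_i\,dm\lesssim e^{-sn}$.

Let $U_i=\bigcap_{\beta\in\operatorname{supp}\sigma_i}S_n(\bar g_i\beta)$, and consider the measure
$$\xi=\sum_ip_i\,1_{U_i}\cdot(\bar g_i)_*\big(\phi_i1_{\{\phi_i\le T\}}m\big)\ \le\ \mu^{2n}*m .$$

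The mass of $\xi$ is $1-o(1)$. Indeed, removing $\mu_n^{\rm bad}$ and making the two truncations costs $o(1)$. Next, suppose $g\in\bar g_i\operatorname{supp}\sigma_i$ and $gx\in S_n(g\beta)$ for all $\beta\in B$. Then $gx\in U_i$. So by (8), restricting to the sets $U_i$ also costs $o(1)$.

For $\beta\in\operatorname{supp}\sigma_i$ we have $J_{\bar g_i}\le2J_{\bar g_i\beta}$. By (1) and (7), the density of $\xi$ is therefore at most
$$T\sum_ip_iJ_{\bar g_i}1_{U_i}\le2T\sum_g\mu^n(g)J_g1_{S_n(g)}\le2e^{(2a-s)n}.$$
Hence the integral of $f_{2n}$ over $\{f_{2n}>4e^{(2a-s)n}\}$ is at most $2(1-\xi(X))=o(1)$. The measure $\mu*\xi$ gives the same conclusion at time $2n+1$, with an extra factor $e^L$ in the threshold.

Thus $\zeta\le a-s/2$. Letting $a\downarrow\zeta$ gives a contradiction. ∎

**Corollary 4.4.** *For every $c>0$ there is $c'>0$ such that, for $t\ge1$,*
$$\|\Phi\|_\infty\le1,\quad\operatorname{Lip}(\Phi)\le e^{4t},\quad\|\Phi\|_{L^1(m)}\le e^{-ct}\quad\Longrightarrow\quad|\nu(\Phi)|\lesssim e^{-c't}.$$

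*Proof.* Let $a>0$ be small. Since $\zeta=0$, Lemma 4.2 applies. Fix $n_0$ such that $e^{an_0}\ge2$ and $\mu^{n_0}\{g:gx\notin S_{n_0}(g)\}\le a$ for every $x$.

Run the chain $x_j=g_jx_{j-1}$, with $x_0\sim m$ and independent $g_j\sim\mu^{n_0}$. Call step $j$ *good* if $x_j\in S_{n_0}(g_j)$. Given the past, each step is bad with probability at most $a$. By Azuma's inequality, the probability of more than $2ak$ bad steps among the first $k$ is at most $e^{-a^2k/2}$.

By (7), a transition restricted to good steps multiplies the supremum of a density by at most $e^{an_0}$. Any transition multiplies it by at most $e^{Ln_0}$. Sum over the at most $2^k$ patterns with at most $2ak$ bad steps. On these patterns, $x_k$ has density at most
$$2^ke^{an_0k}e^{2Lan_0k}\le e^{4Lan_0k}.$$
By (F2),
$$|\nu(\Phi)|\lesssim e^{4t-c_*n_0k}+e^{4Lan_0k-ct}+e^{-a^2k/2}.$$
Take $a<cc_*/(40L)$ and $k=\lceil5t/(c_*n_0)\rceil$. All three terms decay exponentially in $t$. ∎

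## 5. Proof of Theorem A

**Frequency bands.** For $1\le s\le t$, let $\mathcal T(s,t)$ be the set of smooth functions $\varphi$ such that
$$\|\varphi\|_\infty\le1,\qquad\operatorname{Lip}(\varphi)\le e^t,\qquad\varphi=D\Psi\ \text{ for some smooth }\Psi\text{ with }\|\Psi\|_\infty\le e^{-s}.$$
Put $\Delta(s,t)=\sup_{\varphi\in\mathcal T(s,t)}|\nu(\varphi)|\le1$.

Choose smooth probability densities $\vartheta_t$ on $K$, supported in $\exp\{Z\in\mathfrak k:|Z|\le e^{-t}\}$, with $\|\vartheta_t\|_\infty\lesssim e^{dt}$ and $\|\nabla\vartheta_t\|_1\lesssim e^t$. Define
$$\mathcal A_t\varphi(x)=\int_K\varphi(kx)\vartheta_t(k)\,dk .$$
These operators have three properties.

* They do not increase the supremum or the Lipschitz constant, and $\operatorname{Lip}(\mathcal A_t\varphi)\lesssim e^t\|\varphi\|_\infty$.
* By (5), $\mathcal A_tD\Psi=D\Psi'$ with $\|\Psi'\|_\infty\le\|\Psi\|_\infty$.
* We have $\mathcal A_t\varphi-\varphi=D\Psi$ with $\|\Psi\|_\infty\le e^{-t}\|\varphi\|_\infty$. This follows by averaging the identity $\varphi\circ\exp Z-\varphi=D(\varphi_Z\cdot Z)$, where $\varphi_Z=\int_0^1\varphi\circ\exp(rZ)\,dr$.

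Writing $\varphi=\mathcal A_t\varphi+(\varphi-\mathcal A_t\varphi)$, we obtain
$$\Delta(s,u)\lesssim\Delta(s,t)+\Delta(t,u)\qquad(s\le t\le u).\tag{9}$$

Let $\nu_t=\vartheta_t*\nu$. This measure has a density bounded by $\|\vartheta_t\|_\infty$, and $\nu_t\to\nu$ weakly. If $\varphi$ is smooth and $|\varphi|\le1$, then $\mathcal A_{2t}\varphi-\mathcal A_t\varphi$ lies in a fixed multiple of $\mathcal T(t,2t)$. So
$$\|\nu_{2t}-\nu_t\|_{\rm TV}\lesssim\Delta(t,2t).\tag{10}$$

**The main estimate.** Let $t$ be large, $\varphi\in\mathcal T(t,2t)$ and $n=\lfloor t/(2L)\rfloor$. By (5),
$$\varphi\circ g\in\mathcal T(t/2,3t)\qquad(g\in\operatorname{supp}\mu^n).$$
Apply Proposition 3.5 with $M=8L$ and $\alpha=c_0/2$. Put
$$\psi_i=\varphi\circ\bar g_i,\qquad\Phi_i=\int\psi_i\circ\beta\,d\sigma_i(\beta).$$
Stationarity and (1) give
$$|\nu(\varphi)|\le\sum_ip_i|\nu(\Phi_i)|+\varepsilon_n\Delta(t/2,4t).\tag{11}$$

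By (4) and Lemma 3.6(2), using $n\le t/2$,
$$\|\pi(\check\sigma_i)\psi_i\|_2^{2l}\lesssim e^{c_0n/2-c_0t/2}+e^{3t-8Ln}\lesssim e^{-c_0t/4}+e^{-t}.$$
Since $\sigma_i$ is supported in $B(e^{-cn})$, we have $\|\Phi_i-\pi(\check\sigma_i)\psi_i\|_\infty\lesssim e^{-cn}$. Thus $\|\Phi_i\|_{L^1(m)}\le e^{-ct}$ for a new $c>0$.

Also $\|\Phi_i\|_\infty\le1$ and $\operatorname{Lip}(\Phi_i)\le2e^{3t}\le e^{4t}$. By Corollary 4.4, $|\nu(\Phi_i)|\lesssim e^{-c't}$, uniformly in $i$ and $\varphi$. Combining this with (9) and (11),
$$\Delta(t,2t)\lesssim e^{-c't}+\varepsilon_n\big(\Delta(t/2,t)+\Delta(t,2t)+\Delta(2t,4t)\big).\tag{12}$$

**Summation.** Let $E_j=\sup_{i\ge j}\Delta(2^i,2^{i+1})\le1$. Since $\varepsilon_n\to0$, inequality (12) gives
$$E_j\le Ce^{-c'2^j}+\tfrac12E_{j-1}$$
for large $j$. Hence $\sum_jE_j<\infty$. By (10), the absolutely continuous measures $\nu_{2^j}$ converge in total variation. Their limit is $\nu$, so $\nu\ll m$.

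If $\mu$ is free, then $\varepsilon_n$ decays exponentially, and (12) gives $\Delta(t,2t)\lesssim e^{-ct}$. The density of $\nu_{2t}-\nu_t$ then has $L^1$ norm $O(e^{-ct})$ and supremum $O(e^{2dt})$. So its $L^p$ norm decays exponentially whenever $1<p<1+c/(2d)$. Summing over $t=2^j$ shows that $d\nu/dm\in L^p(m)$. ∎

## 6. Sharpness and consequences

**Proof of Proposition B.** Suppose $h<\Lambda$, and fix $0<\varepsilon<(\Lambda-h)/2$. Let $X_n$ be the union of the sets $\{J_g\ge e^{(\Lambda-\varepsilon)n}\}$ over those $g$ with $\mu^n(g)\ge e^{-(h+\varepsilon)n}$. Then $m(X_n)\le e^{(h-\Lambda+2\varepsilon)n}\to0$. Stationarity, (F1) and (F4) give $\nu(X_n)\to1$. So $\nu\perp m$.

Now let $h=\Lambda$, let the generated semigroup be a dense subgroup $\Gamma$, and suppose $\nu$ is not singular. Its absolutely continuous part is stationary, so $\nu=fm$ by uniqueness.

The inequalities $\nu\ge\mu^n(g)g_*\nu$ show that $\log(dg_*\nu/d\nu)$ is bounded for each $g\in\Gamma$. In particular $\{f>0\}$ is $\Gamma$-invariant modulo null sets. By density it is $G$-invariant, so $\nu$ is equivalent to $m$.

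The Furstenberg entropy of $\nu$ is
$$\iint\log\frac{dg_*\nu}{d\nu}(gx)\,d\nu\,d\mu=\Lambda+\iint\big(\log f(x)-\log f(gx)\big)\,d\nu\,d\mu .$$
The last integrand is bounded. Its integral is zero: truncate $\log f$, use stationarity, and pass to the limit by dominated convergence.

So the $\mu$-boundary $(X,\nu)$ has entropy $h$. A boundary of full entropy is the Poisson boundary [KV]. The action of $\Gamma$ on its Poisson boundary is amenable, and so is every extension of that action [Z1]. Hence $\Gamma$ acts amenably on $G$. By Zimmer's theorem [Z2], this forces the identity component of $\overline\Gamma$ to be solvable, contradicting $\overline\Gamma=G$. ∎

**Proof of Corollary C.** Theorem A gives one direction. Proposition B gives the other when $\Gamma$ is dense. A Zariski dense subgroup of $G$ that is not dense is discrete. For discrete subgroups of $\mathrm{PSL}_2(\mathbb R)$, the measure $\nu$ is singular by [Be]; see also [KT]. ∎

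**Proof of Corollary D.** We bound the entropy from below as in [HS]. Let $\Gamma$ be the group generated by $\operatorname{supp}\mu$. By the uniform Tits alternative [Br], two words of length $O_G(1)$ in the support and its inverses freely generate a free group. So every unit vector of $\ell^2(\Gamma)$ is moved by at least $c_G>0$ by some element of $\operatorname{supp}\mu$.

By the parallelogram law, convolution by the lazy measure $\mu'=\frac12(\mu+\delta_1)$ has norm at most $1-c$ on $\ell^2(\Gamma)$, where $c=c(G,p_0)>0$. Therefore
$$H(\mu^n)+\log(n+1)\ge H(\mu'^n)\ge-\log\|\mu'^n\|_2^2\ge2cn ,$$
and $h\ge2c$. On the other hand, $\Lambda\le\sup_{g\in U}\log\|J_g\|_\infty$. This is less than $2c$ if $U$ is a small enough neighbourhood of $K$. Apply Theorem A. ∎

**An explicit example.** Let $\mu$ give mass $\frac12$ to each of the Möbius maps
$$x\mapsto\frac{3x-4}{4x+3},\qquad x\mapsto\frac{6x-8}{4x+3}.$$
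Modulo $5$, the two integer matrices have rank one. Their common kernel is spanned by $(1,2)$, and their images are spanned by $(1,3)$ and $(2,3)$. These three lines are distinct. So every nonempty word has rank one modulo $5$, and its image identifies its first letter. Hence $\mu$ is free and $h=\log2$.

The first map is a rotation of infinite order, and the second does not normalise the rotation group. So the generated group is Zariski dense. Normalised to determinant one, the $2\times2$ matrices have norms $1$ and $\sqrt2$, which gives $2\chi\le\frac12\log2<h$. By Theorem A, the stationary measure has a density in $L^p$ for some $p>1$.
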